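\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\Hess{Hess}
\DeclareMathOperator\dist{dist}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\cD{\mathcal D}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\newcommand\eps{\varepsilon}
\newcommand\p{\partial}
\newcommand\jp[1]{\langle #1\rangle}
\newcommand\nn[1]{|\!|\!|#1|\!|\!|}

\title[Asymmetric MHD equilibria with shear]{Asymmetric analytic MHD equilibria with shear and prescribed profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

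\begin{document}

\begin{abstract}
Grad's argument against asymmetric magnetohydrodynamic (MHD) equilibria rests on the resonances that occur on a dense set of flux surfaces when the pressure and the rotational transform both vary. We prove that all of these resonances can be cancelled at once. For every pressure profile in a space of analytic functions, and every rotational transform in an open set of sheared profiles, there is a real-analytic equilibrium on a solid torus in $\RR^3$ with exactly these profiles, nested flux surfaces, and no axial or reflection symmetry. The construction also works for an open set of analytic metrics. The resonances are cancelled by quadratic interactions of non-resonant waves concentrated in the complex domain.
\end{abstract}

\maketitle

\section{Introduction}

An MHD equilibrium on an oriented Riemannian 3-manifold $(M,g)$ is a vector field $B$ and a function $p$ such that
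\begin{equation}\label{MHD}
\curl B\times B=\nabla p,\qquad \Div B=0 .
\end{equation}
Equivalently, $B$ is a steady Euler flow with Bernoulli function $-p$. In plasma confinement, $M$ is a solid torus filled by nested invariant tori around a closed field line, the axis. The \emph{profiles} are the pressure and the rotational transform $\iota$ (the slope of the field lines), as functions of the enclosed volume. The field has \emph{shear} if $\iota'\ne0$.

On a torus where $\iota$ is rational, every field line has to close. If $p'\neq0$, the integral $\oint d\ell/|B|$ must in addition be the same for all of them \cite{Ne,Ha}. With shear, these two constraints apply on a dense set of tori. This led Grad \cite{G} to doubt that there is a general class of equilibria with smooth pressure in the absence of symmetry. Cardona, Duignan and Perrella \cite{CDP} stated a precise version of his conjecture, and showed that its Riemannian analogue fails when the metric may be adapted to the field.

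The Euclidean statement has since been disproved. G\'omez-Serrano, Liehr and Taylor \cite{GLT} found smooth counterexamples with closed field lines. Landreman \cite{La} found explicit analytic ones, including a family with shear; see also \cite{ICLT,IJ,LS}. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} constructed smooth examples of any knot type with constant $\iota$. With shear their method gives any finite regularity, but not $C^\infty$ \cite[Remark 1.2]{EPP}.

Thus, in the regime $p'\iota'\neq0$ that Grad's argument addresses, the only smooth non-axisymmetric examples we know of are exceptional solutions found through an ansatz, which also dictates their profiles. They leave open whether Grad was right for typical profiles. Our main result shows that he was not. Let $\mathcal O$ be the Banach space of bounded holomorphic functions on $\{|v|<8\}$ that are real on the real axis.

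\begin{theorem}\label{thm1}
There is a non-empty open set $\mathcal U\subset\mathcal O$, whose elements have no critical points in $[0,1]$, with the following property. For every $\iota\in\mathcal U$ and every $P\in\mathcal O$ there are a solid torus $M\subset\RR^3$, a function $v:M\to[0,1]$ and a nowhere vanishing field $B$, all real-analytic up to the boundary, such that:
\begin{enumerate}
\item the level sets of $v$ are nested tori around a closed curve $v^{-1}(0)$, with $\p M=v^{-1}(1)$ and $\operatorname{vol}\{v\le t\}=t$;
\item $B$ is tangent to these tori, has rotational transform $\iota(v)$, and solves \eqref{MHD} with $p=P(v)$;
\item the axis has nowhere vanishing curvature and torsion.
\end{enumerate}
In particular, if $P'\ne0$ on $[0,1]$, then $\nabla p$ vanishes only on the axis, and $p$ is preserved by no non-trivial Killing field and by no orientation-reversing isometry.
\end{theorem}

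We deduce this from a persistence theorem in which flatness plays no role. On $\RR^2\times(\RR/2\pi\ZZ)$ write
\[
z=x+iy,\quad w=x-iy,\quad \psi=zw,\quad \theta=\arg z,\quad g_0=dz\,dw+d\phi^2,
\]
and let $\mu$ be the volume form of $g_0$. Section \ref{s:setting} recalls the straight helical stellarator of amplitude $\eps$. It is a vacuum field with a sheared transform $\iota_\eps(\psi)$ in flux coordinates $X_\eps$.

\begin{theorem}\label{thm2}
There are $\rho,\eps_0,N_0>0$ such that the following holds for $0<\eps<\eps_0$. Let the metric $g$ and the real functions $\iota(\psi)$, $p(\psi)$ have holomorphic extensions with
\[
|g-g_0|\le\eps^{N_0}\ \text{ on }\{|z|,|w|,|\Im\phi|<1/\eps\},\qquad |\iota-\iota_\eps|+|p|\le\eps^{N_0}\ \text{ on }\{|\psi|<4\rho\}.
\]
Then there are an analytic embedding $X$ of $\{\psi\le\rho/2\}$ and an analytic function $\nu(\psi)>0$ such that $X^*\mu_g=\mu$, $\|X-X_\eps\|_{C^3}\le\eps^2$, and
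\[
B=X_*\big(\nu(\iota\p_\theta+\p_\phi)\big)
\]
is an MHD equilibrium for $g$ with pressure $p\circ\psi\circ X^{-1}$.
\end{theorem}

As in \cite{GLT,EPP}, the boundary is an output of the construction. Tuning a configuration to remove finitely many resonances is an established practice \cite{HC,KMC}. Weitzner \cite{W} proposed to remove all of them, order by order in a formal series, by adding harmonics at lower order. Such expansions were continued in \cite{JS}, with convergence left open. We follow this general idea, with a different choice of the added waves.

The proof runs as follows. The linearised equations can be solved in a complex domain, up to two counterterms for each resonant Fourier mode. We give this domain a corner along a totally real 3-manifold $E$. At each point of $E$ the resonant covector is a positive combination of two null covectors of the Laplacian. Wave packets with these null frequencies solve the linearised equations and are not resonant. Their products are resonant, and cancel counterterms with no exponential loss. The helical field provides two families of interaction sites, with independent effects on the two counterterms. A fixed point argument then selects the amplitudes at all scales simultaneously.

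Several ingredients are borrowed. Counterterms come from Moser \cite{Mo}, the correction of errors by quadratic interactions from Nash \cite{Na}, and products of harmonic exponentials from Calder\'on \cite{Ca}. The packets and the commutator estimate in the appendix follow H\"ormander \cite{H1}, as does the use of Schauder's theorem to close an iteration \cite{H2}. The local Fourier expansion in Section \ref{s:packets} is modelled on \cite{DGM}. An embedding is also the main unknown in \cite{EPP}.

Section \ref{s:setting} sets up the equation and the norms. Section \ref{s:linear} treats the linearised equation, and Section \ref{s:packets} the packets. The theorems are proved in Section \ref{s:proof}, and Section \ref{s:disc} gives an extension and some comments. Appendix \ref{app} solves the Laplace equation in our complex domains.

\section{The helical stellarator and the equation for adapted metrics}\label{s:setting}

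A tensor field has \emph{mode} $k=(m,n)\in\ZZ^2$ if its Lie derivatives along $\p_\theta$ and $\p_\phi$ multiply it by $im$ and $in$. We treat $z,w,\phi$ as independent complex variables. A holomorphic object is called real if it is real at real points.

\subsection{The reference field}
Let $f(\psi)=1+\psi/8+\psi^2/192+\dots$ be the entire solution of $4(\psi f''+2f')=f$. Then $h=zf(\psi)e^{-i\phi}$ and $\bar h=wf(\psi)e^{i\phi}$ are harmonic. Put $B_\eps=\nabla(\phi+\eps h+\eps\bar h)$.

\begin{lemma}\label{l:base}
For small $\eps$ there is a real, holomorphic, volume-preserving map $X_\eps$, defined on a fixed complex neighbourhood of the axis, with $X_\eps^*B_\eps=\nu_\eps(\psi)(\iota_\eps(\psi)\p_\theta+\p_\phi)$. The field $X_\eps-\mathrm{id}$ has only the modes $l(1,-1)$, of size at most $(C\eps)^{|l|}$, and
\begin{gather*}
X_\eps=\mathrm{id}+i\eps\nabla(h-\bar h)+O(\eps^2),\qquad \nu_\eps=1+O(\eps^2),\\
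\iota_\eps=\eps^2\big(2+\tfrac58\psi+O(\psi^2)\big)+O(\eps^4).
\end{gather*}
\end{lemma}

\begin{proof}
Give $h,\bar h$ independent complex coefficients $\eps_\pm$. In the coordinates $(ze^{-i\phi},we^{i\phi},\phi)$ the field does not depend on $\phi$, and it projects to a planar Hamiltonian field close to a rotation. The action variable of the latter generates a holomorphic circle action $\Psi_t$ near its zero. Linearise this action by averaging $e^{-t\p_\theta}\circ\Psi_t$, and restore the area form by a radial rescaling. Finally, add to $\phi$ the function of zero mean that makes the $\phi$-component of the field depend only on $\psi$. These steps involve no choices. The result is therefore holomorphic in $\eps_\pm$, real for real data, and equivariant, so the coefficient of $\eps_+^i\eps_-^j$ has mode $(i-j)(1,-1)$. The first-order term $\xi$ is determined by $\p_\phi\xi=\eps\nabla(h+\bar h)$.

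To compute $\iota_\eps$, put $r=\sqrt\psi$, $u=\theta-\phi$ and $Q=rf(r^2)$. The Hamiltonian is $r^2/2+2\eps rQ_r\sin u$, and $B_\eps\theta=-2\eps Qr^{-2}\sin u$. The level curves are $r=r_0-2\eps Q_r\sin u+O(\eps^2)$. A time average over a level curve is the derivative of the enclosed integral with respect to the enclosed area. Hence the average of $B_\eps\theta$ is, to leading order,
\[
4\eps^2\p_\psi(QQ_r/r)=4\eps^2\p_\psi^2(\psi f^2)=\eps^2(2+5\psi/8+\cdots).\qedhere
\]
\end{proof}

\subsection{The equation}
Let $V_0=\iota\p_\theta+\p_\phi$, with the prescribed $\iota$. The unknown is $U=(X,\Phi,\nu,\alpha)$, where $\Phi$ is a function, $\nu=\nu(\psi)$, and $\alpha=A_1(\psi)d\theta+A_2(\psi)d\phi$ with $A_1(0)=0$. With $V=\nu V_0$ and $G=X^*g$, set
\[
F(U)=\big(GV-\alpha-d\Phi,\ \ X^*\mu_g/\mu-1,\ \ \nu(\iota A_1'+A_2')+p'\big).
\]
The equations $F_1=F_2=0$ say that $G$ is adapted to $(V,\alpha+d\Phi,\mu)$ in the sense of \cite{CDP}, and $F_3=0$ says that $i_Vd\alpha=dp$. Since $V$ preserves $\mu$, a zero of $F$ gives an equilibrium.

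All divergences below refer to $\mu$. Write a variation $\dot U$ as $\dot X=DX\,\xi$ and $\dot\Phi=\chi+(\alpha+d\Phi)(\xi)$. Cartan's formula gives
\begin{equation}\label{lin}
DF(U)\dot U=\cL_U\dot U+(L_\xi F_1,\ \Div(F_2\xi),\ 0),
\end{equation}
where
\[
\cL_U\dot U=\big(G([V,\xi]+\dot\nu V_0)+i_\xi d\alpha-\dot\alpha-d\chi,\ \ \Div\xi,\ \ \dot\nu(\iota A_1'+A_2')+\nu(\iota\dot A_1'+\dot A_2')\big).
\]

\subsection{Complex domains and norms}
We fix a small $\rho$ and a large $s\in20\ZZ$, and put $a=3s/4$. Three further parameters are chosen in this order: $R$ large, $\kappa$ small, $\eps$ small. Set
\[
\eta=\eps^2,\qquad e^T=\kappa/\eps .
\]
Constants $C,c>0$ may depend on $\rho$ and $s$, and $C_R$ also on $R$. \emph{An exponent denoted by $C$ is absolute, and in particular independent of $s$.} Frequencies $K$ will satisfy $K\ge1/(6\eta)$, so factors such as $\eta^{-1}$ and $e^T$ are absorbed by $K^C$.

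For small $\delta\geq0$ let $\rho_\delta=\rho+\delta^{1.1}$, $\tau(\psi)=T+\delta-\Re\psi-10|\Im\psi|$, and
\[
\cD_\delta=\big\{|\psi|<\rho_\delta,\ \ \max(|z|,|w|,1)\,e^{4|\Im\phi|}<e^{\tau(\psi)}\big\}.
\]
Put $\|k\|=\max(|m|,|n|/4)$ and $\jp\cdot=(1+|\cdot|^2)^{1/2}$. Define the divisor and the weight
\[
d_k(\psi)=\iota(\psi)m+n,\qquad W_k(\psi)=e^{\tau(\psi)\|k\|}\jp k^a\jp{d_k(\psi)}^{-a}.
\]
In the frame $\p_z,\p_w,\p_\phi$, each component of the mode $k$ of a tensor $u$ is a monomial $z^{l}e^{in\phi}$ or $w^{l}e^{in\phi}$ times a holomorphic function of $\psi$. Let $u_k(\psi)$ be the list of these functions. With suprema over $|\psi|<\rho_\delta$, define
\begin{align*}
\|u\|_{j}^2&=\sum_k\sup W_k^2\sum_{i\le j}\jp k^{2(j-i)}|\p_\psi^iu_k|^2,\\
|u|_\delta&=\sum_k\jp k^{a+10}\sup e^{\tau\|k\|}\sum_{i\le5}|\p_\psi^iu_k| .
\end{align*}
Since $W_{k+l}\le C\jp l^ae^{\tau\|l\|}W_k$, Young's inequality gives
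\begin{equation}\label{prod}
\|uu'\|_j\le C|u|_\delta\|u'\|_j\qquad(j\le2),
\end{equation}
with $C$ independent of $T$. For $\delta=1/K$, Cauchy's estimates give two crude comparisons, valid after decreasing $\delta$ by a fixed factor:
\begin{equation}\label{crude}
\sup_{\cD}|u|\le K^C\|u\|_0,\qquad \|u\|_2+|u|_\delta\le K^{a+C}\sup_{\cD}|u| .
\end{equation}

We also use the chart $(\psi,\vartheta)$, where $\vartheta=(\Theta,\phi)$ and $e^{i\Theta}=ze^{\psi-T}$. In this chart $\p_\theta=\p_\Theta$ and $\mu$ is constant. Its real points form the \emph{edge} $E$. Near $E$, the domain $\cD_\delta$ is the wedge
\[
\Im\Theta>10|\Im\psi|+4|\Im\phi|-\delta,\qquad|\psi|<\rho_\delta .
\]
For modes with $m\ge1$ and $|n|\le4m$ of functions, vector fields and 1-forms, we obtain equivalent norms by using the Fourier coefficients of the chart components and replacing $e^{\tau\|k\|}$ by $e^{(\delta-10|\Im\psi|)m}$.

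A real $U$ is \emph{admissible} on $\cD_\delta$ if
\[
|G-g_0|_\delta\le C\kappa,\qquad|\nu-1|_\delta\le C\eta,\qquad|d\alpha|_\delta\le\eta^2 .
\]
By Lemma \ref{l:base}, the stellarator $U_\eps=(X_\eps,\Phi_\eps,\nu_\eps,d\phi)$ is admissible, where $\phi+\Phi_\eps=(\phi+\eps h+\eps\bar h)\circ X_\eps$. Moreover $F(U_\eps)=O(\eps^{N_0-C})$ on $\cD_\delta$. The point of taking $T$ large is that the helical deformation has size $\kappa$ on $E$, while the shear has the much smaller size $\eta$.

\section{The linearised equation modulo resonances}\label{s:linear}

In this section $U$ is admissible and $0<\delta\le6\eta$. Let
\[
\Gamma=\{m>0,\ m/2\le|n|\le4m\},\qquad\varpi(k)=\jp k^{-1}\big(1+\dist(k,\Gamma\cup-\Gamma)\big).
\]
The Fourier multiplier $\varpi$ records a loss of one derivative near $\pm\Gamma$. It can be inserted on both sides of \eqref{prod}. The next lemma is proved in Appendix \ref{app}.

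\begin{lemma}\label{l:lap}
If $\|f\|_0<\infty$, the equation $\Div G^{-1}d\chi=f$ has a solution with $\|\varpi\chi\|_2\le C\|f\|_0$.
\end{lemma}

Let $\cR_\delta$ be the set of modes with $m>0$ for which $d_k$ has a zero $\psi_k\in[-2\rho,2\rho]$ satisfying
\[
|\psi_k|\le\max\big(\rho+1/m,\ \rho_\delta+1/(2m)\big),
\]
and let $\cR=\cR_0$. These modes have $m\ge1/(3\eta)$. Those in $\cR_\delta\setminus\cR$ have $m\ge\delta^{-1.1}/2$. By Lemma \ref{l:base}, on the disc $|\psi|\le\rho_\delta$,
\begin{equation}\label{div}
|d_k'|\le C\eta|m|,\qquad|d_k|\asymp\eta m|\psi-\psi_k|\ \ (k\in\cR_\delta),\qquad|d_k|\ge c\eta\ \ (0\ne k\notin\pm\cR_\delta).
\end{equation}
A \emph{counterterm} is a sequence $c=(c_k^1,c_k^2)_{k\in\cR_\delta}$. We give it the norm $\|c\|_\delta^2=\sum m^{2a+2}e^{2\delta m}|c_k|^2$, and associate with it the real divergence-free field
\[
e(c)=\sum_k\Big(c_k^1\p_\psi+c_k^2\big(\p_\phi-\tfrac nm\p_\Theta\big)\Big)e^{ik\cdot\vartheta}+\text{c.c.}
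\]
The two entries correspond to the two constraints in the introduction. Let $\psi_k^*$ be the point of $[-\rho_\delta,\rho_\delta]$ nearest to $\psi_k$.

\begin{lemma}\label{l:div}
Let $b$ be a real divergence-free field with no zero mode and $\|\varpi b\|_1<\infty$. There are $c$, a real function $\chi$ and a real divergence-free $\xi$ such that $[V,\xi]+e(c)=b$ and
\[
\|c\|_\delta+\eta\|\xi\|_0+\|\chi\|_0+\eta^{-1}\|i_\xi d\alpha-d\chi\|_1\le C\|\varpi b\|_1 .
\]
In the chart,
\begin{equation}\label{ck}
\big|c_k-(b_k^\psi,b_k^\phi)(\psi_k^*)\big|\le Cm^{-1}|\p_\psi b_k^\psi(\psi_k^*)| .
\end{equation}
\end{lemma}

\begin{proof}
On the mode $k$ we have $[V,\xi]=i\nu d_k\xi-\xi^\psi V'$, where $V'=(\nu\iota)'\p_\theta+\nu'\p_\phi=O(\eta)$. For $k\notin\pm\cR_\delta$ take $\chi=0$ and
\[
\xi=(i\nu d_k)^{-1}b+(i\nu d_k)^{-2}b^\psi V' .
\]
This field is divergence-free, because $\Div[V,\xi]=V\Div\xi$. Near $\pm\Gamma$ we have $|d_k|\ge c|k|$, so \eqref{div} gives $\|\xi\|_1\le C\eta^{-1}\|\varpi b\|_1$ on these modes.

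Now let $k\in\cR_\delta$; the opposite modes are obtained by conjugation. The identity $\p_\psi b^\psi=-imb^\Theta-inb^\phi$ controls two derivatives of $b^\psi$. Choose $c^1$ so that the first-order Taylor polynomial of $b^\psi-c^1$ at $\psi_k^*$ vanishes at $\psi_k$. Define
\[
\xi^\psi=\frac{b^\psi-c^1}{i\nu d_k},\qquad c^2=(b^\phi+\nu'\xi^\psi)(\psi_k^*),\qquad\xi^\phi=\frac{b^\phi+\nu'\xi^\psi-c^2}{i\nu d_k},
\]
and determine $\xi^\Theta$ from $\Div\xi=0$. Then $[V,\xi]+e(c)-b$ is divergence-free and has only a $\Theta$-component, so it vanishes. Estimate \eqref{ck} is immediate.

The chart weight is comparable to its maximum on $|\psi-\psi_k|\le2/m$. Use Taylor's formula there, together with $|\psi-\psi_k^*|\le|\psi-\psi_k|$, and use \eqref{div} elsewhere. This bounds $c$, and gives
\[
\|\xi^\psi\|_1+\|m\xi^\Theta\|_0+\|m\xi^\phi\|_0\le C\eta^{-1}\|\varpi b\|_1 .
\]
Finally,
\[
i_\xi d\alpha=\xi^\psi(A_1'd\Theta+A_2'd\phi)-(A_1'\xi^\Theta+A_2'\xi^\phi)\,d\psi .
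\]
The first term has the required bound. Write the second as $u(\psi)z^me^{in\phi}d\psi$ and take $\chi=z^me^{in\phi}\int_{-\rho_\delta}^\psi u$. Integrate along the real axis and then vertically. Along this path $W_k$ decreases at an exponential rate at least $cm$, so the primitive gains a factor $1/m$. The remaining components of $d\chi$ therefore have the required bound too.
\end{proof}

For data $f=(f_1,f_2,f_3)$, with $f_3$ a function of $\psi$, put
\[
\nn f_\delta=\|f_1\|_1+\eta\|f_2\|_1+\big\|\jp k^{-1}d_kf_2\big\|_1+\|f_3\|_0,\qquad \mathsf e_U(c)=(Ge(c),0,0).
\]

\begin{proposition}\label{p:lin}
For real $f$ with $\nn f_\delta<\infty$ there are a real $\dot U$ and a counterterm $c$ with $\cL_U\dot U+\mathsf e_U(c)=f$ and
\[
\|c\|_\delta+\eta\|(\xi,\chi,\dot\nu,\dot\alpha)\|_0\le C\nn f_\delta .
\]
\end{proposition}

\begin{proof}
First solve $\Div\xi=f_2$. For $k\ne0$ take $f_{2,k}(m\p_\theta+n\p_\phi)/(i|k|^2)$, and for $k=0$ take the radial field with $\xi^\psi=\int_0^\psi f_{2,0}$. Then $\|G[V,\xi]+i_\xi d\alpha\|_1\le C\nn f_\delta$, so we may assume $f_2=0$.

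Put $\dot A_2=\int_0^\psi f_3$ and $\dot A_1=-f_{1,0}(\p_\theta)$. By Lemma \ref{l:lap}, there is a real $\chi_0$ such that $b=G^{-1}(f_1+\dot\alpha+d\chi_0)$ is divergence-free and $\|\varpi b\|_1\le C\nn f_\delta$. Its zero mode is regular and divergence-free, so it equals $b_0^\theta\p_\theta+b_0^\phi\p_\phi$. The choice of $\dot A_1$ gives $\|b_0^\theta\|_1\le C\kappa\nn f_\delta$. Put $\dot\nu=b_0^\phi$, apply Lemma \ref{l:div} to $b-b_0$, and add the resulting $\chi$ to $\chi_0$. The equation now holds up to an error with zero second component and norm at most $C(\kappa+\eta)\nn f_\delta$. Repeat the procedure on this error and sum the geometric series.
\end{proof}

\section{Wave packets and their interactions}\label{s:packets}

Let $K\ge1/(6\eta)$ be a power of two and $\delta=1/K$. A \emph{background of size $K$} is an admissible $U$ on $\cD_\delta$ with two further properties near $E$, in the chart. First, $G-X_\eps^*g_0=O(\eta)$ in $C^3$. Second, the coefficients of $\cL_U$ and of $D^2F(U)$, as operators on the fields $\xi$ and $\chi$, have derivatives up to order $0.85s$ bounded by $C$. We suppose that backgrounds are given for successive sizes, and that consecutive ones differ by $O(K^{C-0.8s})$ on $\cD_{1/K}$, together with their first few derivatives. The construction at size $K$ uses no background of larger size.

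\subsection{Null covectors}
For $\zeta=\omega\,d\psi+m\,d\Theta+n\,d\phi$,
\begin{equation}\label{symb}
-g_0^{-1}(\zeta,\zeta)=4\psi(m+i\omega)^2+4m(m+i\omega)-n^2 .
\end{equation}
On $E$, with $m=1$, this vanishes at $\omega=0$, $n=\pm2\sqrt{1+\psi}$. There its $\omega$-derivative is imaginary, its $n$-derivative is real, and neither is zero. By the implicit function theorem, $G$ has two real null covectors $\zeta_\pm(x)$ near these directions at each $x\in E$. Normalise them by positive factors so that
\[
\zeta_++\zeta_-=\omega^\circ(x)\,d\psi+d\Theta-\iota\,d\phi,\qquad\text{and put}\qquad Z=G^{-1}(\zeta_+-\zeta_-).
\]
The covector $\zeta_++\zeta_-$ annihilates both $V$ and $Z$.

\begin{lemma}\label{l:geom}
We have $\omega^\circ=\kappa\Re(A(\psi)e^{i(\Theta-\phi)})+O(\kappa^2)$ in $C^2$, where $A(0)=145/48$. The leading term vanishes on two sheets, numbered $i=1,2$. Within distance $O(\kappa)$ of the sheet $i$,
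\[
Z^\psi/Z^\phi=\kappa\varrho_i(\psi)+O(\kappa^2),\qquad\varrho_1(0)=-\varrho_2(0)\ne0 .
\]
The functions $A,\varrho_i$ are smooth and independent of the parameters.
\end{lemma}

\begin{proof}
Near $E$, Lemma \ref{l:base} gives $G=g_0+2i\eps\Hess h+O(\kappa^2)$. The first-order corrections are therefore real-linear in $h_*=\kappa e^{i(\Theta-\phi)}$, with coefficients smooth in $\psi$. We compute them at $\psi=0$. After a complex rotation the point is $(z,w)=(1,0)$, and
\[
\eps(h_{zz},h_{zw},h_{ww},h_{z\phi},h_{w\phi},h_{\phi\phi})=h_*\big(0,\tfrac14,\tfrac1{96},-i,-\tfrac i8,-1\big).
\]
For $m=1$ the unperturbed vectors $g_0^{-1}(i\zeta_\pm)$ have components $(2,2,\pm2i)$. On them $\eps\Hess h$ takes the values $h_*H_\pm$, with $H_\pm=\frac{145}{24}\pm9$. To first order the null condition is $4(1+i\omega)-n^2-2ih_*H_\pm=0$, so
\[
\omega_\pm=\tfrac12H_\pm\Re h_*,\qquad n_\pm=\pm2\big(1+\tfrac14H_\pm\Im h_*\big).
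\]
The normalising factors satisfy $t_++t_-=1$ and $t_+n_++t_-n_-=O(\eta)$. Hence $t_+-t_-=-\frac94\Im h_*$ and $\omega^\circ=\frac{145}{48}\Re h_*$. Finally $Z^\phi=2+O(\kappa)$ and
\[
iZ^\psi=2(t_+-t_-)-2i\eps\Hess h(2\p_z,2i\p_\phi)=-\tfrac92\Im h_*-8ih_* .
\]
On the two sheets $h_*=\pm i\kappa$, and the last expression is $\pm\frac72\kappa$.
\end{proof}

We take $\rho$ so small that $A\neq0$ and $\varrho_1\ne\varrho_2$ on $[-2\rho,2\rho]$.

\subsection{Packets}
Let $x_0\in E$, and let $\zeta_0=(\omega_0,k_0)$ be a real covector with $m_0\asymp K$, $|n_0|\le3m_0$ and $|\omega_0|\le m_0$. Let $\Upsilon$ be a polynomial times a decaying complex Gaussian. The \emph{packet} with these data is obtained from
\[
\Upsilon\big(\sqrt K(x-x_0)\big)e^{i\zeta_0\cdot(x-x_0)}
\]
by periodising in $\vartheta$ and discarding the modes with $|k-k_0|>K^{2/3}$. It is an entire function of $(z,w,\phi)$. Its Fourier coefficients are again Gaussians times polynomials, in the variables $\sqrt K(\psi-\psi_0)$ and $(k-k_0)/\sqrt K$.

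For small $\rho$, the factor $e^{-10m|\Im\psi|}$ dominates the growth of these coefficients in $\Im\psi$. Hence on $\cD_\delta$ the packet is $O(K^{-\infty})$ unless $|\Im x|\le K^{-0.9}$. By Poisson summation, it is $O(K^{-\infty})$ outside the $K^{-0.48}$-neighbourhood of $x_0$. Inside, it equals the displayed expression up to $O(K^{-\infty})$.

\begin{lemma}\label{l:beam}
Let $x_0\in E$, $|\psi_0|\le\rho$ and $m_0\in[K,2K]$. For each sign there are packets $\xi,\chi$ of frequency $m_0\zeta_\pm(x_0)$ such that
\[
\cL_U(\xi,\chi,0,0)=O(K^{C-0.4s})\quad\text{on }\cD_\delta .
\]
The profile of $\xi$ is $(G^{-1}\zeta_\pm(x_0)+O(K^{-1/2}))e^{iY\cdot SY/2}$, with a polynomial error of bounded degree. Here $\Im S\ge c$, and $S$ depends smoothly on the 1-jet of $G$. The packets depend continuously on $U$ and $x_0$.
\end{lemma}

\begin{proof}
Put $Y=\sqrt K(x-x_0)$ and expand the equations in powers of $K^{-1/2}$. As $\zeta_\pm(V)\ne0$, the first equation determines $\xi$ from $\chi$ order by order, with leading term parallel to $G^{-1}\zeta_\pm$. The leading operator in $\Div\xi=0$ is then a non-zero multiple of
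\[
-i\p_\zeta\mathsf p\cdot\p_Y+\p_x\mathsf p\cdot Y,\qquad\mathsf p=G^{-1}(\zeta,\zeta),
\]
evaluated at $(x_0,m_0\zeta_\pm/K)$. It annihilates $e^{iY\cdot SY/2}$ when $S\p_\zeta\mathsf p+\p_x\mathsf p=0$. Since $\p_\omega\mathsf p\ne0$, this determines the symmetric matrix $S$ from its $\vartheta\vartheta$-block. Take that block to be $i/10$ times the identity, times the $\Theta$-component of the covector. For \eqref{symb} with $\psi=0$ and $m=1$, one finds $\Im S=\operatorname{diag}(\frac12,\frac1{10},\frac1{10})$. Positivity persists for small $\rho$ and $\kappa$.

On polynomials times this Gaussian, the leading operator acts as $-i\p_\zeta\mathsf p\cdot\p_Y$. So each higher-order equation has a unique polynomial solution vanishing on $Y^\psi=0$. Stop at order $0.85s$ and apply Taylor's formula.
\end{proof}

\subsection{Placing the packets}
Put $J=\sqrt K+\eta K$, so that $J/K\to0$ as $\eps\to0$. A \emph{label of size $K$} is a tuple $\gamma=(\psi_\gamma,m_\gamma,\sigma_\gamma,\omega_\gamma,i)$ with $i\in\{1,2\}$ and
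\begin{align*}
\psi_\gamma&\in[-\rho,\rho]\cap K^{-1/2}\ZZ,&m_\gamma&\in[K,2K]\cap\sqrt K\,\ZZ,\\
\sigma_\gamma&\in[0,2\pi)\cap\tfrac{2\pi}{\lceil R\sqrt K\rceil}\ZZ,&\omega_\gamma&\in[-RJ,RJ]\cap\tfrac{2\pi\sqrt K}R\ZZ .
\end{align*}
Given an offset $o_\gamma\in[0,\sqrt{\kappa K}]$, we place $\gamma$ at the point $x_\gamma=(\psi_\gamma,\vartheta_\gamma)$ with $\vartheta_\gamma=(\sigma_\gamma+\iota(\psi_\gamma)\phi_\gamma,\phi_\gamma)$, where
\begin{equation}\label{place}
m_\gamma\big(\omega^\circ(x_\gamma)+\iota'(\psi_\gamma)\phi_\gamma\big)=\omega_\gamma+o_\gamma .
\end{equation}
Here we fix one crossing of this field line with the sheet $i$, having $|\phi|\le3\pi$. By Lemma \ref{l:geom}, equation \eqref{place} has a unique solution within $O(\kappa)$ of it. Note that $|m_\gamma\omega^\circ(x_\gamma)|\le CRJ$. For two labels, the larger of size $K$, put
\[
D(\gamma,\gamma')=\sqrt K|x_\gamma-x_{\gamma'}|+|m_\gamma-m_{\gamma'}|/\sqrt K .
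\]

\begin{lemma}\label{l:sep}
The offsets can be chosen, independently of the backgrounds, so that $D(\gamma,\gamma')\ge c\kappa^{-1/10}$ whenever $\gamma\ne\gamma'$.
\end{lemma}

\begin{proof}
First use the background $U_\eps$, and choose the offsets one at a time. As $o_\gamma$ varies, $\sqrt Kx_\gamma$ sweeps a segment of length $\asymp\kappa^{-1/2}$. Suppose that another label comes within $D$-distance $\kappa^{-1/10}$ of this segment. Up to boundedly many choices of lift of the angles, its values of $\sqrt K\psi$, $m/\sqrt K$ and $\sqrt K\sigma$ are then fixed to within $C\kappa^{-1/10}$. By \eqref{place}, its value of $\omega/\sqrt K$ is fixed to within $C$. There are at most $C_R\kappa^{-3/10}$ such labels. Together they exclude a length at most $C_R\kappa^{-4/10}\ll\kappa^{-1/2}$, so an offset is available.

Passing to another background moves each $x$ along its field line to the point $x'$ with $\omega^\circ_{\rm new}(x')+\iota'(\psi)(\phi'-\phi)=\omega^\circ(x)$. This map does not depend on the label, and it is $C^1$-close to the identity for small $\eps$. The maps for consecutive sizes differ by $O(K^{-1})$. So the separation persists.
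\end{proof}

We need to estimate sums of the form
\begin{equation}\label{sum}
u_k(\psi)=\sum_\gamma y_\gamma H_\gamma(Y,l)\,e^{im_\gamma\omega^\circ(x_\gamma)(\psi-\psi_\gamma)-ik\cdot\vartheta_\gamma},
\end{equation}
where $Y=\sqrt K(\psi-\psi_\gamma)$, $l=(k-k_\gamma)/\sqrt K$ and $k_\gamma=m_\gamma(1,-\iota(\psi_\gamma))$. The labels have size $K$ or $K/2$, and each term is restricted to $|k-k_\gamma|\le3K^{2/3}$.

\begin{lemma}\label{l:sum}
Let $H_\gamma$ be holomorphic in $Y$. Suppose that its derivatives up to a sufficiently large absolute order are bounded by $\exp(C|\Im Y|^2-c|\Re Y|^2-c|l|^2)$ where $|d_k(\Re\psi)|\le2\sqrt K$, and by $K^C\exp(C|\Im Y|^2)$ elsewhere. Then, for $j\le2$,
\[
\sum_k\sup_{|\psi|\le2\rho}e^{-20m|\Im\psi|}\jp{d_k}^{4-2a}|\p_\psi^ju_k|^2\le C_RJ^{2j+1}\sum_\gamma|y_\gamma|^2 .
\]
\end{lemma}

\begin{proof}
The region $|d_k|\ge\sqrt K$ is harmless, since $a$ is large. Take $\psi$ real, and extend \eqref{sum} to real $n=t-\iota(\psi)m$ with $|t|\le2\sqrt K$. By \eqref{place}, the phase becomes
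\begin{equation}\label{phase}
(\omega_\gamma+o_\gamma)(\psi-\psi_\gamma)-m\sigma_\gamma-t\phi_\gamma+O\big(\eta(|Y|+|l_1|)^2\big),
\end{equation}
with corresponding bounds on the derivatives of the error. Fix $t$. Integrate by parts in $\psi$ and sum by parts in $m$. The inner product of two terms in $L^2(d\psi;\ell^2_m)$, without their coefficients $y$, is then $O(\jp\Delta^{-10})$. Here $\Delta$ is the distance between the two labels in the variables $(\sqrt K\psi,m/\sqrt K,\sqrt K\sigma,\omega/\sqrt K)$, with $\sigma$ taken modulo $2\pi$. Schur's test gives
\begin{equation}\label{bessel}
\sum_m\int|u|^2d\psi\le C_R\sum|y_\gamma|^2 .
\end{equation}
The same bound holds for $\p_tu$, and each $\psi$-derivative costs a factor $C_RJ$. Sobolev's inequality in $t$ bounds the weighted sum over $n$. Sobolev's inequality in $\psi$, at scale $1/J$, bounds the supremum over real $\psi$ at the cost of a factor $J$.

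On the line $\Im\psi=y$ the same argument applies, with an extra factor $\exp(CRJ|y|+CKy^2)$. The weight turns this into $e^{-cK|y|}$. Sobolev's inequality in $y$, at scale $1/K$, now costs only $\int Ke^{-cK|y|}dy\le C$.
\end{proof}

\subsection{Producing a given counterterm}
Write $|c_k|_\kappa^2=|c_k^1/\kappa|^2+|c_k^2|^2$, and define $\|c\|_{\delta,\kappa}$ by using $|c_k|_\kappa$ in $\|c\|_\delta$. A \emph{target of size $K$} is a finite sequence $t=(t_k)$, indexed by the $k\in\cR$ with $K\le m<2K$, such that $\sum|t_k|_\kappa^2\le1$.

At $x_\gamma$ we put two variations $u_\gamma$ and $v_\gamma$. They are multiples of the packets of Lemma \ref{l:beam} with frequencies $m_\gamma\zeta_+$ and $m_\gamma\zeta_-$. Call $(\gamma',\gamma)$ a \emph{near pair of size $K$} if the larger label has size $K$ and $D(\gamma,\gamma')\le K^{0.1}$. Put
\[
q=\sum_{\text{near pairs of size }K}D^2F(U)(u_{\gamma'},v_\gamma)+\text{c.c.},\qquad N=K^{a+1-2s}.
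\]

\begin{proposition}\label{p:control}
Let $\lambda>0$, and take $R$ large, then $\kappa$ small, then $\eps$ small. Given targets, there are $u_\gamma,v_\gamma=O(K^{C-s})$, depending continuously on the background and the target $t$ of their own size, with the following property. Let $U'$ be admissible with $|G'-G|_\delta\le K^{-1}$, and let $r$ be real with $\nn r_\delta\le N/K$. Then $\cL_{U'}\dot U+\mathsf e_{U'}(c)=q+r$ has a solution with
\[
\|c-K^{-2s}t\|_{\delta,\kappa}<\lambda N,\qquad\|(\xi,\chi,\dot\nu,\dot\alpha)\|_0\le K^CN .
\]
\end{proposition}

\begin{proof}
\emph{The diagonal terms.} On fields $\xi,\xi'$, the leading part of $D^2F_1$ is $G(\nabla_V\xi,\nabla\xi')+G(\nabla_V\xi',\nabla\xi)$. Since $\zeta_-(V)=-\zeta_+(V)$, its value on the two packets at $x_\gamma$ is, to leading order, the product of their Gaussians times
\[
m_\gamma^2\,G^{-1}(\zeta_+,\zeta_-)\,\zeta_+(V)\,(\zeta_+-\zeta_-).
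\]
The two middle factors are bounded away from zero, by \eqref{symb}. Give $u_\gamma$ the amplitude $K^{-s}$. Choose the amplitude of $v_\gamma$ so that this leading part of $G^{-1}D^2F_1(u_\gamma,v_\gamma)$ is
\begin{equation}\label{lead}
K^{-2s}(Z/Z^\phi)(x_\gamma)\times\big(\text{the term $\gamma$ of \eqref{sum}}\big),
\end{equation}
where $H_\gamma$ is a Gaussian with $H_\gamma(0)=1$. The numbers $y_\gamma$ are still to be chosen.

Set $n=-\iota(\psi)m$ in this term of \eqref{sum}. By \eqref{phase}, it becomes
\begin{equation}\label{atom}
y_\gamma\big(H^\circ_\gamma(Y,l_1)+O(\sqrt\kappa)\big)e^{i\omega_\gamma(\psi-\psi_\gamma)-im\sigma_\gamma}.
\end{equation}
Here $H_\gamma^\circ$ is the Gaussian obtained for $G=g_0$ and $l_2=0$, and the error has Gaussian decay with its derivatives. Note that $H^\circ_\gamma$ depends only on the \emph{cell} $(\psi_\gamma,m_\gamma)$.

\emph{The coefficients.} By Lemma \ref{l:geom} we can solve
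\[
\varrho_1(\psi_k)y_k^1+\varrho_2(\psi_k)y_k^2=t_k^1/\kappa,\qquad y_k^1+y_k^2=t_k^2,
\]
with $\sum|y_k^i|^2\le C$. For fixed $m$ the points $\psi_k$ are at least $c/J$ apart. Using disjoint bumps of width $c/J$, choose $y^i(\psi,m)$ with
\[
y^i(\psi_k,m)=y^i_k,\qquad\sum_m\int|\p_\psi^jy^i|^2d\psi\le CJ^{2j-1}\quad(j\le2).
\]
For any function $u(\psi,m)$, the sum of the $|u(\psi_k,m)|^2$ is at most $C\|u\|_*^2$, where
\[
\|u\|_*^2=\sum_m\int\big(J|u|^2+J^{-1}|\p_\psi u|^2\big)d\psi .
\]

Split $y^i$ by a smooth partition of unity into pieces supported where $|Y|+|l_1|\le C$, one for each cell. Divide each piece by $H^\circ$. Expand the quotient in a Fourier series with periods $R/\sqrt K$ in $\psi$ and $\lceil R\sqrt K\rceil$ in $m$. Keep the $\psi$-frequencies of modulus at most $RJ$. The coefficients are indexed by the labels with this cell and this $i$, and we call them $y_\gamma$. Parseval's identity gives
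\begin{equation}\label{ybound}
\sum|y_\gamma|^2\le C/J .
\end{equation}
Multiply the series by $H^\circ$ again and sum over the cells. We recover $y^i$ up to two errors. The periodic copies of the pieces contribute $O(e^{-cR^2})$ to $\|\cdot\|_*$. The discarded frequencies contribute $O(1/R)$, by the bound on $\p_\psi^2y^i$. In both cases the sum over cells is controlled by the decay of $H^\circ$. By \eqref{bessel} and \eqref{ybound}, the error in \eqref{atom} contributes at most $C_R\sqrt\kappa$.

Let $b^\psi,b^\phi$ be the corresponding components of the sum of the terms \eqref{lead}. Replacing $\varrho_i(\psi_\gamma)$ by $\varrho_i(\psi)$ changes each profile by $O(K^{-1/2})$. Hence Lemma \ref{l:geom} and the preceding estimates give
\begin{equation}\label{hit}
\Big(\sum_{k\in\cR_\delta}\big|K^{2s}(b_k^\psi,b_k^\phi)(\psi_k)-t_k\big|_\kappa^2\Big)^{1/2}\le C/R+C_R\sqrt\kappa .
\end{equation}

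\emph{The other terms.} Define $b^\Theta$ by $\Div b=0$, and add the conjugate modes. Lemma \ref{l:sum} and \eqref{ybound} give $\|b\|_1\le C_RN$ and $\|b^\Theta\|_1\le C_RNJ/K$. We claim that
\begin{equation}\label{qb}
\nn{q-(Gb,0,0)}_\delta\le C_R\big(J/K+\exp(-c\kappa^{-1/5})\big)N .
\end{equation}
Expand the coefficients of $D^2F$ at $x_\gamma$. Up to $O(K^{C-2.4s})$, which is negligible by \eqref{crude}, $q$ is then a sum of packets, and we apply Lemma \ref{l:sum}.

In the diagonal terms, the lower-order parts gain $K^{-1/2}$. The component $Z^\Theta=\iota Z^\phi-\omega^\circ Z^\psi$ is $O(RJ/K)$. The second component of $q$ has the same order as the first, but it enters $\nn\cdot_\delta$ with a factor at most $C(\eta+\jp{d_k}/K)$.

Now take $\gamma'\ne\gamma$. The product of the two packets carries a factor $\exp(-cK|x_\gamma-x_{\gamma'}|^2)$. At its central frequency,
\begin{equation}\label{off}
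|d_k|\ge c|m_\gamma-m_{\gamma'}|-CK|x_\gamma-x_{\gamma'}|-C .
\end{equation}
Its Fourier coefficients are Gaussian, of width $\sqrt K$, about that frequency. So where $|d_k|\le2\sqrt K$ its profile satisfies the hypothesis of Lemma \ref{l:sum} with an extra factor $Ce^{-cD(\gamma,\gamma')^2}$. Summing over $\gamma'$ with Lemma \ref{l:sep} proves \eqref{qb}.

\emph{Conclusion.} Apply Lemma \ref{l:div}, for $U'$, to $b$. By \eqref{ck}, \eqref{hit} and Lemma \ref{l:sum} with $j=1$, its counterterm is within $(C/R+C_R\sqrt\kappa+C_RJ/(\kappa K))N$ of $K^{-2s}t$. What remains of $q+r$ is bounded as in \eqref{qb}. Solve for it with Proposition \ref{p:lin}. The additional counterterm is small compared with $\lambda N$, even after division by $\kappa$.
\end{proof}

\section{Cancellation of the resonances}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $K_j=2^j$, $\delta_j=1/K_j$ and $N_j=K_j^{1-5s/4}$. Let $j_0$ be the largest index with $K_{j_0}\le1/(3\eta)$. Denote by $\mathcal K$ the set of sequences $t=(t^{(j)})_{j\ge j_0}$, where $t^{(j)}$ is a target of size $K_j$. It is convex, and compact in the product topology. We run an iteration for every $t\in\mathcal K$, choose $t$ so that the counterterms add up to zero, and then check that for this $t$ the limit solves $F=0$.

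\medskip\noindent\textbf{Step 1: the iteration.}
We construct $U_j$ and $r_j$ on $\cD_{\delta_j}$, continuous in $t$, with $\nn{r_j}_{\delta_j}\le N_j/K_j$. Start with $U_{j_0}=U_\eps$ and $r_{j_0}=F(U_\eps)$. The bound holds if $N_0$ is large.

At step $j$ write $K=K_j$ and $j'=\max(j_0,\lceil0.9j\rceil)$. Use $U_{j'}$ as the background of size $K$. Let $\Pi_j=\sum(u_\gamma+v_\gamma)+\text{c.c.}$, summed over the labels of size $K$, and let $q_j$ be the corresponding $q$. Apply Proposition \ref{p:control} with $U'=U_j$ and $r=r_j$. Counterterms outside $\cR$ have $m\ge K^{1.1}/2$, so they are $O(K^{-\infty})$ on $\cD_{\delta_{j+1}}$, and we drop them. We obtain $\dot U_j$ and a counterterm $c^{(j)}$ supported in $\cR$ with
\begin{gather}
\nn{q_j+r_j-\cL_{U_j}\dot U_j-\mathsf e_{U_j}(c^{(j)})}_{\delta_{j+1}}<N_j/K^2,\label{it1}\\
\sup_{\cD_{0.9\delta_j}}|\dot U_j|<K^{C-5s/4},\qquad\|c^{(j)}-K^{-2s}t^{(j)}\|_{\delta_j,\kappa}<\lambda N_j .\label{it2}
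\end{gather}
These conditions are convex in $(\dot U_j,c^{(j)})$ and open in $t$. A partition of unity on $\mathcal K$ therefore makes the choice continuous. Put
\[
U_{j+1}=U_j+\Pi_j-\dot U_j,\qquad S_{j+1}=\sum_{j_0\le i\le j}c^{(i)},\qquad S_{j_0}=0 .
\]
Define $r_{j+1}$ to be the radial retraction of
\begin{equation}\label{res}
F(U_{j+1})-\mathsf e_{U_{j+1}}(S_{j+1})
\end{equation}
onto the ball of radius $N_{j+1}/K_{j+1}$ for the norm $\nn\cdot_{\delta_{j+1}}$.

The increment $U_{j+1}-U_j$ is $O(K^{C-s})$ on $\cD_{0.9\delta_j}$. By \eqref{crude}, it is $O(K^{C-s/4})$ in the norm $|\cdot|_{\delta_{j+1}}$. Near $E$ each derivative in the chart costs at most $CK^{1.1}$, and $1.1\times0.85<1$. For large $s$, all the $U_j$ are thus admissible, the $U_{j'}$ are backgrounds as in Section \ref{s:packets}, and $|G_j-G_{j'}|_{\delta_j}\le K^{-1}$. So the iteration continues indefinitely, and $U_j$ converges uniformly on $\cD_0$ to a real holomorphic $U$.

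\medskip\noindent\textbf{Step 2: the choice of $t$.}
Define $\mathcal T(t)^{(i)}$ to be the restriction of $t^{(i)}-K_i^{2s}\sum_jc^{(j)}$ to $K_i\le m<2K_i$. By \eqref{it2}, its norm as a target is at most
\[
\lambda\sum_j(K_i/K_j)^{5s/4-1}e^{-K_i/K_j}\le C\lambda .
\]
Take $\lambda=1/C$. Then $\mathcal T$ maps $\mathcal K$ to itself. It is continuous, since the series converges uniformly in $t$ for each $i$. By the Schauder--Tychonoff theorem it has a fixed point, and there
\[
\sum_jc^{(j)}=0 .
\]
From now on $t$ is this fixed point. We have $\|c^{(i)}\|_{\delta_i}\le CN_i$. For $m\le K_j$ use $S_j=-\sum_{i\ge j}c^{(i)}$, and for $m>K_j$ use $S_j=\sum_{i<j}c^{(i)}$. This gives
\begin{equation}\label{Sj}
\|S_j\|_{\delta_j}\le C\sum_{i\ge j}N_i+C\sum_{i<j}N_ie^{-K_j/(2K_i)}\le CN_j .
\end{equation}

\medskip\noindent\textbf{Step 3: the retractions do nothing.}
We prove by induction that
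\begin{equation}\label{ind}
F(U_j)=\mathsf e_{U_j}(S_j)+r_j .
\end{equation}
This holds for $j_0$. Assume it up to $j$. By \eqref{Sj}, $F(U_i)=O(K_i^{C-5s/4})$ for $i\le j$. Since $K_{j'}\ge K^{0.9}$, both $F(U_{j'})$ and $U_j-U_{j'}-\sum_{j'\le i<j}\Pi_i$ are $O(K^{C-9s/8})$. Taylor's formula and \eqref{lin} then give, on $\cD_{0.8\delta_j}$,
\begin{multline*}
F(U_{j+1})=F(U_j)-\cL_{U_j}\dot U_j+\cL_{U_{j'}}\Pi_j\\
+D^2F(U_{j'})\Big(\tfrac12\Pi_j+\sum_{j'\le i<j}\Pi_i,\ \Pi_j\Big)+O(K^{C-17s/8}).
\end{multline*}
The difference $(\mathsf e_{U_{j+1}}-\mathsf e_{U_j})(S_{j+1})$ can be included in the last term. We estimate the terms in the norm $\nn\cdot_{\delta_{j+1}}$.

The last term is at most $K^{C-11s/8}$, by \eqref{crude}.

By Lemma \ref{l:beam}, $\cL_{U_{j'}}\Pi_j=O(K^{C-1.4s})$. The coefficients of $\cL_{U_{j'}}$ are holomorphic on $\cD_{cK^{-0.9}}$. So, up to $O(K^{-\infty})$, the modes of this term lie within $K^{0.95}$ of the packet frequencies or their opposites. There $\jp{d_k}\asymp\jp k$, and the norm is at most $K^{C-1.4s}$.

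The quadratic term is $q_j$ plus at most $K^C$ other products of packets, each of size $O(K^{C-1.9s})$. A product of a packet with a conjugate packet is $O(K^{-\infty})$, because they concentrate on different edges. So is a product of two packets whose centres are more than $K^{-0.42}$ apart. The remaining products are concentrated where $|d_k|\ge cK^{0.6}$. For two $u$'s or two $v$'s this holds because the two values of $\zeta(V)$ have the same sign. For a pair $u_{\gamma'},v_\gamma$ that is not near, it follows from \eqref{off}. By \eqref{prod}, these products contribute at most $K^{C-1.9s+0.4a}=K^{C-1.6s}$.

Each of the three exponents $11/8$, $1.4$ and $1.6$ exceeds $5/4$. For large $s$, \eqref{it1} therefore shows that \eqref{res} has norm at most $2N_j/K^2\le N_{j+1}/K_{j+1}$. This proves \eqref{ind}.

By \eqref{Sj} and \eqref{ind}, $F(U)=0$ on $\cD_0$. This open set contains the real solid torus $\{\psi\le\rho/2\}$. There $X-X_\eps=O(K_{j_0}^{C-s})$ in $C^3$, so $X$ is an embedding with the stated properties.
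\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix a small $\eps$. For a large integer $L$, the metric $g=dx^2+dy^2+(1+x/L)^2d\phi^2$ satisfies the hypothesis of Theorem \ref{thm2}. Its $L$-fold cover embeds isometrically in $\RR^3$ by
\begin{equation}\label{emb}
(x,y,\phi)\mapsto\big((L+x)\cos(\phi/L),\ (L+x)\sin(\phi/L),\ -y\big).
\end{equation}
The lifted equilibrium has rotational transform $L\iota$, and $v=2\psi/\rho$ is proportional to the enclosed volume. A dilation makes the total volume equal to one. Let $\mathcal U$ consist of the functions $L\iota(\rho v/2)$ with $\sup|\iota-\iota_\eps|<\eps^{N_0}/2$. They have shear by Lemma \ref{l:base}. Given $P\in\mathcal O$, apply Theorem \ref{thm2} to $p=b^{-2}P(v)$ with a large constant $b$, and multiply the field by $b$.

Before bending, the axis is $z=-2i\eps e^{i\phi}+O(\eps^2)$ in $C^3$. For large $L$ its image has curvature $2\eps+O(\eps^2)$ and torsion of modulus $1+O(\eps)$. If $P'\ne0$, every symmetry of $p$ preserves the axis. A closed curve invariant under a non-trivial Killing flow of $\RR^3$ is a circle, and an orientation-reversing isometry changes the sign of the torsion. Both are therefore excluded.
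\end{proof}

\section{An extension and discussion}\label{s:disc}

The same construction gives knotted examples.

\begin{corollary}
There is $L_0$ such that, for all coprime positive integers with $n_1/n_2\ge L_0$, the $(n_1,n_2)$ torus knot is, up to mirror image, the axis of an analytic equilibrium in $\RR^3$ with nested pressure tori, $p'\ne0$ and $\iota'\ne0$.
\end{corollary}

\begin{proof}
Take $L=n_1/n_2$ in \eqref{emb}, and pass to the $n_1$-fold cover. The projection of the axis to the $(x,y)$-plane is an embedded closed curve, traversed once per period. So the image of the axis is a torus knot on the corresponding surface of revolution. A sufficiently thin tube $\{\psi\le\psi_0\}$ is then embedded.
\end{proof}

Theorem \ref{thm1} shows that Grad's conjecture, as stated in \cite{CDP}, cannot be rescued by asking for analyticity, shear and generic profiles in $\mathcal O$. Theorem \ref{thm2} shows that the resonances are compatible with an open set of analytic metrics. In \cite{CDP} the metric is fitted to a given field. Here the metric and both profiles are given, and only the shape of the plasma is fitted.

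The result has limitations. Our equilibria have large aspect ratio, and their pressure varies little compared with $|B|^2$. We make no claim about stability. The fixed point argument gives neither uniqueness nor smooth dependence on the profiles. Finally, the freedom of the boundary is used at every scale, so the theorems say nothing about existence in a prescribed domain.

\appendix
\section{The Laplace equation in the complex domain}\label{app}

We prove Lemma \ref{l:lap}. Let $\mathsf P=\Div G^{-1}d$, and let $\mathsf P_0$ be the flat Laplacian. It suffices to find $\chi$ with
\begin{equation}\label{approx}
\|\varpi\chi\|_2\le C\|f\|_0,\qquad\|\mathsf P\chi-f\|_0\le C\kappa\|f\|_0,
\end{equation}
and to iterate. By symmetry we consider only modes with $m\ge0$. On $u(\psi)z^me^{in\phi}$, the operator $\mathsf P_0$ acts as
\[
\mathsf P_ku=4\psi u''+4(m+1)u'-n^2u .
\]
We split $f$ according to whether $k$ belongs to $\Gamma'=\{m<|n|<3m\}$.

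For $m\ge1$ and $|n|\le4m$, consider the Riccati equation
\begin{equation}\label{ric}
\psi\Lambda_k'+(m+1)\Lambda_k+\psi\Lambda_k^2=n^2/4 .
\end{equation}
The inverse of $\psi\p_\psi+m+1$ is $u\mapsto\int_0^1t^mu(t\psi)\,dt$. By contraction, \eqref{ric} has a holomorphic solution with $|\Lambda_k|\le5m$ on $|\psi|\le1/50$. Thus $\exp\int\Lambda_k$ is a zero-free solution of $\mathsf P_ku=0$.

\subsection{Modes outside $\Gamma'$}
Let $\psi_*=-\rho_\delta$ if $|n|\le m$, and $\psi_*=\rho_\delta$ otherwise. The regular solution of $\mathsf P_ku=0$ does not vanish at $\psi_*$; in the second case its Taylor coefficients are non-negative. So $\mathsf P_ku=f_k$ has a unique holomorphic solution with $u(\psi_*)=0$. We claim that, for small $\eta$,
\begin{equation}\label{ell}
\sup W_k\big(\jp k^2|u|+\jp k|u'|+|u''|\big)\le C\sup W_k|f_k| .
\end{equation}
Together with \eqref{prod}, this gives \eqref{approx} for these modes.

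The term $u''$ is controlled by the others and by $f_k$: use the equation for $|\psi|\ge\rho/2$, and Cauchy's estimate elsewhere. For bounded $k$ the claim is standard. If it fails, there is therefore a sequence with $\eta\to0$ and $K=\|k\|\to\infty$ for which $W_k(|u|+|u'|/K)$ has maximum $1$, attained at points $\psi_j\to\psi_0$, while $K^{-2}W_kf_k\to0$. Assume that $k/K\to(\hat m,\hat n)$, and rescale by $Y=K(\psi-\psi_j)$. In the limit we obtain a non-zero solution of
\[
4\psi_0u''+4\hat mu'-\hat n^2u=0,\qquad|u(Y)|\le Ce^{\Re Y+10|\Im Y|}.
\]
It is defined on the plane or, if $\psi_j$ stays within $O(1/K)$ of the boundary, on a half-plane with outer normal $\psi_0$. If $K\Im\psi_j\to\pm\infty$, then $|\Im Y|$ may be replaced by $\pm\Im Y$.

Hence every exponent $\ell$ occurring in $u$ has the form
\[
\ell=1-it+\sigma\bar\psi_0,\qquad\sigma\ge0,\quad|t|\le10 .
\]
Here $\sigma=0$ in the case of the plane, and $t=\pm10$ if $K\Im\psi_j\to\pm\infty$. The exponent satisfies
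\[
4\ell d=\hat n^2,\qquad d:=\hat m+\psi_0\ell=\hat m+\sigma|\psi_0|^2+O(\rho).
\]
Either $\hat m=1$ or $|\hat n|=4$, and $|\psi_0|\geq\rho$ when $\sigma\neq0$. It follows that $\hat m+\sigma|\psi_0|^2\ge c\sqrt\rho$. So $\arg d=O(\sqrt\rho)$, and $\arg\ell=-\arg d$ unless $\ell=0$.

Suppose that $\Im\psi_0>0$. Then $\Im\ell=-10-\sigma\Im\psi_0<0$, so $\Im d>0$. But the smallness of $\arg\ell$ forces $\Im\psi_0<\Re\psi_0$, and then $\Im d=\Im\psi_0-10\Re\psi_0<0$. This is a contradiction. The case $\Im\psi_0<0$ is symmetric, so $\psi_0$ is real. Now
\[
0=\Im(\ell d)=-t(\hat m+2\psi_0\Re\ell),
\]
and the bracket is positive. Hence $t=0$, and $K\Im\psi_j$ is bounded. Positivity of the bracket also singles out one simple root, so $u$ is a multiple of $e^{\ell Y}$.

If $|n|\le m$, then $\ell\le1/3$. If $|n|\ge3m$, then $\ell>1$. Since $\ell=1+\sigma\psi_0$, in both cases $\sigma>0$ and $\psi_0$ has the sign of $\psi_*$. So $K(\psi_*-\psi_j)$ is bounded, and the limit $u$ has a zero. This contradiction proves \eqref{ell}.

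\subsection{Modes in $\Gamma'$}
We work in the chart $(\psi,\vartheta)$, with the weight $e^{(\delta-10|\Im\psi|)m}$. It gives equivalent norms on $\Gamma$, where $\jp{d_k}\asymp\jp k$. By \eqref{ric}, on $\Gamma$,
\[
\mathsf P_0=\mathsf Q_0(\p_\psi-D),\qquad D_k=\Lambda_k-m,\qquad\mathsf Q_0=4\big(\psi\p_\psi+m+1+\psi(m+\Lambda_k)\big).
\]
For small $\rho$, the integral formula above and a Neumann series give $\tilde f=\mathsf Q_0^{-1}f$ with $\|\tilde f\|_1\le C\|f\|_0$. Differentiating \eqref{ric} gives $\Lambda_k'(0)=-\Lambda_k(0)^2/(m+2)$. Hence, for $k\in\Gamma$,
\begin{equation}\label{mono}
|D_k|\le6m,\qquad D_k'\le-cm\quad\text{for real }\psi .
\end{equation}

\emph{Factorisation.} Write $\operatorname{Op}(\beta)u=\sum_k\beta(\psi,\vartheta,k)u_k(\psi)e^{ik\cdot\vartheta}$. By \eqref{ric}, $D_k$ differs by $O(1)$ from a simple root $D_k^0$ of the principal symbol of $\mathsf P_0$, viewed as a polynomial in $\p_\psi$. By the implicit function theorem, the principal symbol of $\mathsf P$ has a root $D_k^0+\beta$. The symbol $\beta$ is smooth and homogeneous of degree one in $k$. It is $O(\kappa|k|)$, with several derivatives, in the weighted algebra of absolutely convergent Fourier series.

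Put $\mathsf A=D+\operatorname{Op}(\beta)$, extending the symbols by zero outside $\Gamma$. Write $\mathsf P=\mathsf p_0\p_\psi^2+\mathsf p_1\p_\psi+\mathsf p_2$, with $\mathsf p_j$ of order $j$ in $\vartheta$. Then
\[
\mathsf P=\mathsf Q(\p_\psi-\mathsf A)+\mathsf R,\qquad\mathsf Q=\mathsf p_0\p_\psi+\mathsf p_1+\mathsf p_0\mathsf A,\qquad\mathsf R=\mathsf p_0\mathsf A'+(\mathsf p_1+\mathsf p_0\mathsf A)\mathsf A+\mathsf p_2 .
\]
The operator $\mathsf R$ contains no $\p_\psi$. It vanishes on $\Gamma$ when $G=g_0$, and its symbol of order two always vanishes there. On any smaller cone it is thus of order one, with norm $O(\kappa)$. Likewise $\mathsf Q-\mathsf Q_0$ is of order one, with norm $O(\kappa)$.

Choose smooth homogeneous cut-offs $\chi_1(k),\chi_2(k)$ supported inside $\Gamma$, with $\chi_1=1$ on $\Gamma'$ and $\chi_2=1$ on the support of $\chi_1$. Let $\mathsf B=\chi_2\operatorname{Op}(\beta)\chi_2$. We show below that
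\begin{equation}\label{ode}
u'=(D+\mathsf B)u+\tilde f
\end{equation}
has a holomorphic solution supported in $\Gamma$ with $\|mu\|_0\le C\|m\tilde f\|_0$. The equation then bounds $\|u\|_1$ and $\|\varpi u\|_2$ by $C\|f\|_0$.

Take $\chi=\chi_1u$. Commuting with $\chi_1$ gains one order, so $(\p_\psi-\mathsf A)\chi-\tilde f$ is $O(\kappa\|f\|_0)$ in $\|\cdot\|_1$. The factorisation gives \eqref{approx} for the modes of $\mathsf P\chi-f$ in $\Gamma$. Modes outside $\Gamma$ arise only from a mode $k$ of $\chi$ and a mode $l$ of the coefficients with $|l|\ge c|k|$. They gain two derivatives from $|G-g_0|_\delta\le C\kappa$, and satisfy the same bound.

\emph{Solution of \eqref{ode}.} Truncate to finitely many modes, using a smooth truncation in $\mathsf B$. The estimates will be uniform, so Montel's theorem removes the truncation. Conjugation by $m$ preserves the bounds on $\mathsf B$, so it is enough to obtain $\|u\|_0\le C\|\tilde f\|_0$.

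For real $\psi$ write $(D+\mathsf B)^*=\mathsf S+\mathsf T$, with $\mathsf S$ self-adjoint and $\mathsf T$ skew-adjoint on $\ell^2$. For $v$ compactly supported in $(-\rho_\delta,\rho_\delta)$, integration by parts gives
\[
\|v'+\mathsf Tv+\mathsf Sv\|_{L^2}^2\ge\big((-\mathsf S'+[\mathsf S,\mathsf T])v,v\big)_{L^2}\ge c\|m^{1/2}v\|_{L^2}^2 .
\]
The second inequality uses \eqref{mono}, and the fact that $\mathsf B'$, $[D,\mathsf B]$ and $[\mathsf B,\mathsf B^*]$ have order one and norm $O(\kappa)$. The latter follows from Schur's test, since the symbols are Lipschitz in $k$ up to bounded terms. By duality, \eqref{ode} has a solution on the real interval with
\[
\|m^{1/2}u\|_{L^2}+\|m^{-1/2}u'\|_{L^2}\le C\|\tilde f\|_{L^2}.
\]
The one-dimensional Sobolev inequality then gives $\sum_k\sup|u_k|^2\le C\|\tilde f\|_{L^2}^2$ on that interval. (The constant weight $e^{\delta m}$ is included in $\ell^2$ throughout.)

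As a solution of a finite holomorphic linear system, $u$ extends to the disc. Integrate \eqref{ode} along vertical segments. The weight decays at rate $10m$, while $D+\mathsf B$ is bounded by $(6+C\kappa)m$. Hence $\|u\|_0\le C\|\tilde f\|_0+\frac7{10}\|u\|_0$. This completes the proof of Lemma \ref{l:lap}.\qed

\end{document}
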